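\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ort}{\mathrm{O}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bs}{\backslash}
\newcommand{\tp}{{}^t}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
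\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfd}{\mathbf{d}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\sL}{\mathsf{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Orthogonal periods and the variance of genera]{Orthogonal periods, adjoint $L$-values and the variance of genera of quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the variance of the periods of a cusp form on $\GL_n(\Z)\bs\GL_n(\R)$ over the genera of integral quadratic forms, ordered by determinant. The result holds for every $n\ge2$ and every signature, with a power saving error term. The variance is diagonalized by the cuspidal automorphic representations $\pi$. On each of them it is the integral of a matrix coefficient over the real orthogonal group, multiplied by $L(1,\pi,\Ad)/(4L(2,\pi\times\tilde\pi))$.

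A theorem of this kind was proved for binary forms by Luo, Rudnick and Sarnak. Our proof glues pairs of forms in the same genus to the even unimodular form of signature $(n,n)$ and applies a Maass--Selberg relation on $\GL_{2n}$. It follows that for $n\ge3$ cusp forms exhibit square root cancellation on almost all genera, and that the exponent $1/2$ cannot be improved.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec intro}

A genus of integral quadratic forms in $n$ variables determines a finite union of closed orbits of an orthogonal group in the space of lattices. The distribution of such orbits has been studied through modular forms of half-integral weight \cite{Duke}, through unipotent flows \cite{EO}, and through effective adelic dynamics \cite{EMMV}. For positive definite forms in $n\ge3$ variables, Einsiedler, Margulis, Mohammadi and Venkatesh prove that a large genus is equidistributed up to some negative power of its size \cite[Theorem 3.1]{EMMV}. The exponent is not made explicit. This leaves the problem of determining the true size of the fluctuations.

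For binary forms the fluctuations are understood. Luo, Rudnick and Sarnak \cite{LRS} group the closed geodesics on the modular surface by discriminant and compute the variance of the resulting measures on cusp forms. On a cuspidal representation $\pi$ it is a constant times $L(\frac12,\pi)$ times the symmetrized classical variance of the geodesic flow. Suzuki and Wakatsuki \cite{SW} prove a mean value theorem for toric periods on quaternion algebras over number fields. The first proof uses the Shimura correspondence and the second a prehomogeneous zeta function, and both tools are specific to forms of $\GL_2$.

In three or more variables it is natural to group forms by genus; see \cite{GGSW}, where moments of the masses of ternary genera are computed. The corresponding orthogonal periods are not expected to be Euler products. They are conjecturally related to the metaplectic double cover of $\GL_n$ (see \cite{Jac} and \cite{CO}), so there is no moment of $L$-functions to which the problem reduces. To our knowledge the variance has not been determined for any $n\ge3$. We determine it here for all $n$.

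The statements require some notation. Fix $n\ge2$ and a signature $(p,q)$ with $p+q=n$. The group $\GL_n$ acts on symmetric matrices by $g\cdot S=gS\tp g$. Let $J=\diag(1_p,-1_q)$ and let $\Ort_J=\Ort(p,q)$ be its stabilizer in $\GL_n(\R)$. A symmetric matrix is \emph{even} if it is integral with even diagonal entries, that is, if it is the Hessian of an integer valued quadratic form. By a \emph{form} we mean an even matrix $S$ of signature $(p,q)$. A class is a $\GL_n(\Z)$-orbit of forms, and $\Aut(S)$ is the stabilizer of $S$. Two forms are in the same genus if they are equivalent under $\GL_n(\Z_\ell)$ for every prime $\ell$.

Let $\GL_n(\R)^1$ be the group of matrices of determinant $\pm1$ and let
\[
\cY_n=\GL_n(\Z)\bs\GL_n(\R)^1 .
\]
We view functions on $\cY_n$ as functions on $\GL_n(\R)$ that are invariant under positive scalars. Let $\cC$ be the space of smooth vectors in the cuspidal subspace of $L^2(\cY_n)$, with its $L^2$-Sobolev norms $\norm{\cdot}_r$. For a form $S$ choose $g_S\in\GL_n(\R)$ with $g_S\cdot J=S$. For $\phi\in\cC$ and a genus $\cG$ set
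\[
\mu_S(\phi)=\int_{g_S^{-1}\Aut(S)g_S\bs\Ort_J}\phi(g_So)\,do,
\qquad
\mu_\cG(\phi)=\sum_{S\in\GL_n(\Z)\bs\cG}\mu_S(\phi).
\]
The measures are normalized in Section \ref{ss measures}. The domain of integration has finite volume unless $S$ is an isotropic binary form, and in that case the integral converges because $\phi$ is rapidly decreasing.

The \emph{discriminant form} of $S$ is the finite group $\Delta_S=\Z^n/\Z^nS$ with the quadratic form $x\mapsto xS^{-1}\tp x\bmod2\Z$. The numbers
\[
D_\cG=\abs{\det S},\qquad e_\cG=\#\Ort(\Delta_S)
\]
depend only on the genus $\cG$ of $S$. For example, if $D_\cG$ is a product of $j$ distinct odd primes then $e_\cG=2^j$. We normalize the periods by
\[
\tilde\mu_\cG=e_\cG^{1/2}\,D_\cG^{-(n-1)/4}\,\mu_\cG .
\]
This is the counterpart of the division by the fourth root of the discriminant in \cite{LRS}. For $n\ge3$ it agrees, up to a factor $D_\cG^{o(1)}$, with division by the square root of the total mass $\vol(\cG)=\mu_\cG(1)$. We check this in Appendix \ref{app volume}.

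\subsection{The main result: Existence of the variance}

\begin{theorem}\label{thm exist}
There are continuous hermitian forms $\cB$ and $\cB'$ on $\cC$, an integer $r=r(n)$ and a number $\delta=\delta(n)>0$ with the following properties. Let $\phi,\phi'\in\cC$ and $X\ge2$.
\begin{enumerate}
\item\label{part sharp} We have
\[
\sum_{D_\cG\le X}\tilde\mu_\cG(\phi)\overline{\tilde\mu_\cG(\phi')}
=\int_0^X\big(\cB(\phi,\phi')\log x+\cB'(\phi,\phi')\big)\,dx
+O\big(\norm\phi_r\norm{\phi'}_rX^{1-\delta}\big).
\]
\item\label{part smooth} For $W\in C_c^\infty((0,2))$ we have
\begin{multline*}
\sum_\cG\tilde\mu_\cG(\phi)\overline{\tilde\mu_\cG(\phi')}\,W\Big(\frac{D_\cG}X\Big)
=\int_0^\infty W\Big(\frac xX\Big)\big(\cB(\phi,\phi')\log x+\cB'(\phi,\phi')\big)\,dx\\
+O\big(\norm W_r\norm\phi_r\norm{\phi'}_rX^{1/2}\big),
\end{multline*}
where $\norm W_r=\sum_{j\le r}\norm{(x\frac d{dx})^jW}_{L^2(dx)}$.
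\end{enumerate}
The implied constants depend only on $n$.
\end{theorem}

The leading term in part \eqref{part sharp} is $\cB(\phi,\phi')X\log X$. As in \cite{LRS} we call $\cB$ the \emph{arithmetic variance}. The logarithm reflects the fact that many genera share a determinant.

\subsection{The main result: The arithmetic factor}

Let $\pi$ be a cuspidal automorphic representation of $\GL_n(\A_\Q)$ that has trivial central character and is unramified at all primes. Its smooth $\GL_n(\hat\Z)$-fixed vectors form a subspace $\cC_\pi$ of $\cC$. These subspaces are mutually orthogonal and their sum is dense in $\cC$. Write $R$ for right translation. The \emph{classical variance} on $\cC_\pi$ is
\[
\cV(\phi,\phi')=\int_{\Ort_J}\langle R(o)\phi,\phi'\rangle\,do .
\]
It converges absolutely, with no assumption that $\pi$ is tempered (Lemma \ref{lem coeff}). We write $L(s,\pi\times\tilde\pi)$ for the Rankin--Selberg $L$-function without its archimedean factor, and $L(1,\pi,\Ad)>0$ for its residue at $s=1$.

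\begin{theorem}\label{thm factor}
The spaces $\cC_\pi$ are mutually orthogonal for $\cB$, and for $\phi,\phi'\in\cC_\pi$ we have
\[
\cB(\phi,\phi')=\frac{L(1,\pi,\Ad)}{4\,L(2,\pi\times\tilde\pi)}\;\cV(\phi,\phi').
\]
\end{theorem}

By continuity this determines $\cB$ on all of $\cC$. For positive definite forms and Maass forms the result reads as follows. Put $\zeta^*(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$.

\begin{corollary}\label{cor maass}
Let $\phi\in\cC_\pi$ be right $\Ort(n)$-invariant, viewed as a function of a positive definite matrix, and suppose that $\abs\phi^2$ has mean value one on $\cY_n$. Then, summing over positive definite genera,
\[
\sum_{D_\cG\le X}\frac{e_\cG}{D_\cG^{(n-1)/2}}\,
\bigg|\sum_{S\in\GL_n(\Z)\bs\cG}\frac{\phi(S)}{\#\Aut(S)}\bigg|^2
\sim\frac{\zeta^*(2)\cdots\zeta^*(n)}{2^{n+2}}\,
\frac{L(1,\pi,\Ad)}{L(2,\pi\times\tilde\pi)}\,X\log X .
\]
\end{corollary}

\subsection{The main result: Square root cancellation}

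The mean value of $\phi$ over a genus is $\mu_\cG(\phi)/\vol(\cG)$. The next statement shows that, for cusp forms, the true exponent in the equidistribution of a typical genus is $1/2$. Note that the number of genera with $D_\cG\le X$ is $\gg X$ for large $X$.

\begin{corollary}\label{cor sqrt}
Let $n\ge3$, $\phi\in\cC$ and $0<\varepsilon<1$.
\begin{enumerate}
\item\label{part almost} For all but $O_{\phi,\varepsilon}(X^{1-\varepsilon})$ of the genera with $D_\cG\le X$ we have
\[
\frac{\abs{\mu_\cG(\phi)}}{\vol(\cG)}\le D_\cG^{\varepsilon}\,\vol(\cG)^{-1/2}.
\]
\item\label{part omega} If $\cB(\phi,\phi)\ne0$ then there is no $\kappa>0$ such that $\mu_\cG(\phi)\ll\vol(\cG)^{1/2-\kappa}$ for all $\cG$. When $q=0$ this applies to every non-zero right $\Ort(n)$-invariant $\phi$.
\item\label{part linnik} For the forms grouped by determinant we have
\[
\sum_{D\le X}D^{-(n-1)/2}\,\Big|\sum_{D_\cG=D}\mu_\cG(\phi)\Big|^2\ll_{\phi,\varepsilon}X^{1+\varepsilon}.
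\]
\end{enumerate}
\end{corollary}

As in \cite{LRS}, we treat only cuspidal test functions. For $n=2$ our grouping is finer than the one in \cite{LRS}, which is why the arithmetic factors differ. For the grouping by determinant we prove the upper bound in part \eqref{part linnik} and not an asymptotic formula.

\subsection{The method of proof and the main local identity}

We work on $\GL_{2n}$, with the parabolic subgroup $P$ of type $(n,n)$ and the split orthogonal group $H=\Ort(n,n)$. The $H$-period of an Eisenstein series induced from $P$ unfolds to a sum over the primitive sublattices of rank $n$ in the even unimodular lattice of signature $(n,n)$. By Nikulin's theory of gluing \cite{Nik}, a non-degenerate sublattice amounts to two forms in the same genus together with an isometry of their discriminant forms. The open orbits therefore produce the sum in Theorem \ref{thm exist}, including the weight $e_\cG$. The closed orbit, which consists of the totally isotropic sublattices, produces the Petersson inner product. The remaining orbits do not contribute, by cuspidality.

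The open and closed terms are compared by a Maass--Selberg relation. Periods of truncated Eisenstein series were computed in this way by Jacquet and Rallis \cite{JR} and by Jacquet, Lapid and Rogawski \cite{JLR}. Matringe, Offen and Yang \cite{MOY}, building on \cite[Example 6]{JLR}, compare the two terms on a group of twice the rank in order to detect linear, twisted linear and Galois periods of the inducing data. We use the same comparison. For their symmetric pairs the open term is an Euler product and the closed term is the square of the period. For the orthogonal pair the roles are exchanged, and the open term is an infinite sum of squares of periods.

The constant in Theorem \ref{thm factor} comes from the intertwining operator. Its finite components give the quotient of $L$-values. At the real place we apply it to a section supported on one open orbit and integrate the result over the closed orbit. The main local identity, Proposition \ref{prop local}, evaluates this double integral as the classical variance. The reason is that the maximal isotropic subspaces transversal to a non-degenerate $n$-plane are the graphs of the anti-isometries between the plane and its orthogonal complement.

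\section{Notation and preliminaries}

Implied constants depend only on $n$ unless otherwise indicated. The Sobolev index $r$ may increase from one estimate to the next. Vectors are rows.

\subsection{Measures and test functions}\label{ss measures}

On $\GL_n(\R)$ we use $d^\times g=\abs{\det g}^{-n}\prod dg_{ij}$. On symmetric and on alternating matrices we use $dS=2^{-n}\prod_{i\le j}dS_{ij}$ and $dB=\prod_{i<j}dB_{ij}$. Thus Lebesgue measure on $\Mat_n(\R)$ is
\begin{equation}\label{eq lebesgue}
dY=dS\,dB,\qquad Y=\tfrac12S+B .
\end{equation}
The Haar measures $d^1g$ on $\GL_n(\R)^1$ and $do$ on $\Ort_J$ are determined by
\begin{equation}\label{eq gauge}
d^\times g=d^1g\,d^\times t\quad(t=\abs{\det g}),\qquad
d^\times g=\frac{dS}{\abs{\det S}^{(n+1)/2}}\,do\quad(S=g\cdot J),
\end{equation}
where $d^\times t=dt/t$. The inner product on $L^2(\cY_n)$ is taken with respect to $d^1g$.

For a smooth function $F$ on a homogeneous space we write $\norm F_r=\sum_{\deg\fx\le r}\norm{\fx F}_{L^2}$. Here $\fx$ runs over the monomials in a fixed basis of the Lie algebra, acting on the right.

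For $W\in C_c^\infty(\R_{>0})$ and $X>0$ put
\[
\widetilde W(s)=\int_0^\infty W(x)x^{s-1}\,dx,\qquad W_X(x)=X^{-1}W(x/X),\qquad\partial W=-\frac d{dx}(xW).
\]
Then $\widetilde{W_X}(s)=X^{s-1}\widetilde W(s)$ and $\widetilde{\partial W}(s)=(s-1)\widetilde W(s)$. Moreover,
\begin{equation}\label{eq dilation}
X\frac d{dX}W_X=\partial(W_X)=(\partial W)_X,\qquad\norm{W_X}_r=X^{-1/2}\norm W_r .
\end{equation}
If $\widetilde W(1)=0$ then $W^\flat(x)=-x^{-1}\int_0^xW$ lies in $C_c^\infty(\R_{>0})$ and
\begin{equation}\label{eq primitive}
\partial W^\flat=W,\qquad\widetilde{W^\flat}(1)=\widetilde W'(1),\qquad\norm{W^\flat}_r\le2\norm W_r .
\end{equation}
The inequality follows from the Plancherel formula on the line $\Re s=\frac12$.

\subsection{The symmetric pair}

Let $G=\GL_{2n}(\R)^1$, $\Gamma=\GL_{2n}(\Z)$ and $K=\Ort(2n)$. For a subgroup $G'$ of $G$ write $\Gamma_{G'}=\Gamma\cap G'$. Let $P=MU$ be the group of block upper triangular matrices of type $(n,n)$ in $G$. We use the coordinates
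\[
\bfu(Y)=\begin{pmatrix}1&Y\\0&1\end{pmatrix},\quad
\bfm(a,b)=\begin{pmatrix}\tp a^{-1}&0\\0&b\end{pmatrix},\quad
\bfd(a)=\begin{pmatrix}a&0\\0&\tp a^{-1}\end{pmatrix},\quad
w=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
where $\abs{\det a}=\abs{\det b}$, and we put $\bfa(t)=\bfd(t^{1/2n}1_n)$ for $t>0$. Note that
\begin{equation}\label{eq commute}
w\bfd(a)=\bfm(a,a)w,\qquad\bfd(a)\bfu(Y)\bfd(a)^{-1}=\bfu(aY\tp a).
\end{equation}
If $g_{\mathrm{low}}$ is the matrix formed by the last $n$ rows of $g\in G$, set
\[
y(g)=\det(g_{\mathrm{low}}\,\tp g_{\mathrm{low}})^{-1}.
\]
The function $y$ is left $\Gamma_PU$-invariant and right $K$-invariant. We have $y(\bfm(a,b))=\abs{\det b}^{-2}$ and $y(\bfa(t))=t$, and the modulus character of $P$ is $y^n$.

We write $Q_0$ for the matrix $w$ when it is viewed as a symmetric matrix, and we let $H\simeq\Ort(n,n)$ be its stabilizer in $G$. Since $n\ge2$, the quotient $\Gamma_H\bs H$ has finite volume. The group $P\cap H$ consists of the elements $\bfd(a)\bfu(B)$ with $B$ alternating, and $H=(P\cap H)K_H$ where $K_H=K\cap H$. We normalize the Haar measure of $H$ by
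\begin{equation}\label{eq haar}
dh=d^\times a\,dB\,dk,\qquad h=\bfd(a)\bfu(B)k,
\end{equation}
where $dk$ is the probability measure on $K_H$.

\subsection{Growth estimates}

For $g\in\GL_m(\R)^1$ let $\lambda(g)$ be the length of a shortest non-zero vector of $\Z^mg$. This function is bounded. On a Siegel set, $\lambda(g)^{-1}$ and the norm of $g$ are bounded by powers of each other. Put $\cY_P=\Gamma_PU\bs G$. For $g=u\,\bfa(t)\diag(g_1,g_2)k$ with $u\in U$, $g_i\in\GL_n(\R)^1$ and $k\in K$, put $\lambda_M(g)=\min(\lambda(g_1),\lambda(g_2))$.

\begin{lemma}\label{lem minkowski}
Let $g\in G$.
\begin{enumerate}
\item\label{part lower} We have $\lambda(g)\ge\min(y(g),y(g)^{-1})^{1/2n}\lambda_M(g)$.
\item\label{part upper} If $y(g)\ge1$ then $\lambda(ug)\ll\lambda(g)^{1/(n+1)}$ for all $u\in U$.
\item\label{part count} For $y_0>0$, the number of $\gamma\in\Gamma_P\bs\Gamma$ with $y(\gamma g)\ge y_0$ is $O_{y_0}(\lambda(g)^{-2n^3})$.
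\end{enumerate}
\end{lemma}

\begin{proof}
The last $n$ rows of $g$ span a primitive sublattice of $\Z^{2n}g$ of covolume $y(g)^{-1/2}$. Let $\lambda_2$ be its minimum, and let $\lambda_1$ be the minimum of the projection of $\Z^{2n}g$ to its orthogonal complement. Then $\lambda(g)\ge\min(\lambda_1,\lambda_2)$, which gives \eqref{part lower}.

Neither $\lambda_1$ nor $\lambda_2$ changes when $g$ is replaced by $ug$. We have $\lambda(ug)\le\lambda_2$. Minkowski's first theorem, applied to a sublattice of rank $n+1$, gives $\lambda(ug)^{n+1}\ll\lambda_1y(g)^{-1/2}$. Since $\lambda$ is bounded, \eqref{part upper} follows.

The cosets in \eqref{part count} correspond to the primitive sublattices of $\Z^{2n}g$ of rank $n$ and covolume at most $y_0^{-1/2}$. By Minkowski's second theorem each of them contains $n$ independent vectors of length $O_{y_0}(\lambda(g)^{1-n})$, and it is determined by these vectors. The lattice $\Z^{2n}g$ has $O_{y_0}(\lambda(g)^{-2n^2})$ vectors of that length.
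\end{proof}

The Sobolev inequality provides $N_0$ and $r$ such that
\begin{equation}\label{eq sobolev}
\abs{F(g)}\ll\lambda(g)^{-N_0}\norm F_r
\end{equation}
for smooth $F$ on $\cY_{2n}$. The same holds on $\cY_P$ with $\lambda_M$ in place of $\lambda$, uniformly for $y(g)$ in a compact subset of $\R_{>0}$.

A function $F$ on $\cY_P$ is \emph{cuspidal} if $m\mapsto F(mg)$ is cuspidal on $\Gamma_M\bs M$ for every $g$. We fix a sufficiently regular parameter for Arthur's truncation operator on $\cY_{2n}$. The cutoff attached to $P$ then has the form $y(g)>T$ for a real number $T\ge1$, and we denote the operator by $\Lambda^T$.

\begin{lemma}[Arthur]\label{lem arthur}
For $N,N'\ge0$ there is an integer $r$ such that the following estimates hold, with constants depending also on $N$ and $N'$.
\begin{enumerate}
\item\label{part arthur G} For smooth $F$ on $\cY_{2n}$,
\[
\sup\lambda^{-N'}\abs{\Lambda^TF}\ll\sum_{\deg\fx\le r}\sup\lambda^N\abs{\fx F}.
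\]
\item\label{part arthur M} For smooth cuspidal $F$ on $\cY_P$ and $t>0$,
\[
\sup_{y=t}\lambda_M^{-N'}\abs F\ll\sum_{\deg\fx\le r}\sup_{y=t}\lambda_M^N\abs{\fx F}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first estimate is \cite[Lemma 1.4]{Art}. The second is the same lemma for $\GL_n\times\GL_n$, applied to the functions $(g_1,g_2)\mapsto F(\bfa(t)\diag(g_1,g_2)k)$ with $k\in K$. These are cuspidal, so truncation leaves them unchanged.
\end{proof}

\subsection{Pseudo-Eisenstein series}

For a function $\Phi$ on $\cY_P$ put
\[
E_\Phi(g)=\sum_{\gamma\in\Gamma_P\bs\Gamma}\Phi(\gamma g).
\]
Let $\cD$ be the space of smooth cuspidal functions $\Phi$ on $\cY_P$ such that $\norm\Phi_r<\infty$ for all $r$ and $y(\operatorname{supp}\Phi)$ lies in a compact subset of $\R_{>0}$.

\begin{lemma}\label{lem decay}
Let $I\subset\R_{>0}$ be compact and $N\ge0$. There is an integer $r$ such that
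\[
E_{\abs\Phi}(g)\ll_{I,N}\lambda(g)^N\norm\Phi_r
\]
for all $\Phi\in\cD$ with $y(\operatorname{supp}\Phi)\subset I$.
\end{lemma}

\begin{proof}
The Sobolev inequality on $\cY_P$ and Lemma \ref{lem arthur}\eqref{part arthur M} bound $\abs\Phi$ by any prescribed power of $\lambda_M$, times a Sobolev norm. By Lemma \ref{lem minkowski}\eqref{part lower} we may replace $\lambda_M$ by $\lambda$, which is left $\Gamma$-invariant. Now sum over $\gamma$ using Lemma \ref{lem minkowski}\eqref{part count}.
\end{proof}

We identify functions on $\cY_{2n}$ and $\cY_P$ with right $\GL_{2n}(\hat\Z)$-invariant functions on the corresponding adelic quotients. Let $\Phi\in\cD$. The constant term of $E_\Phi$ along a proper standard parabolic subgroup other than $P$ is zero, and its constant term along $P$ is
\begin{equation}\label{eq constant}
(E_\Phi)_P=\Phi+\cM\Phi,\qquad\cM\Phi(g)=\int_{U(\A)}\Phi(wug)\,du .
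\end{equation}
This is the unfolding in \cite[II.1.7]{MW95}, which uses only cuspidality and absolute convergence. It follows that $(E_\Phi)_P$ is cuspidal and that
\begin{equation}\label{eq truncation}
E_\Phi=\Lambda^TE_\Phi+E_\Psi,\qquad\Psi=(E_\Phi)_P\cdot\mathbf 1_{y>T}.
\end{equation}

The next estimate is uniform in the support of $\Phi$. It is the source of the cancellation in Theorem \ref{thm exist}.

\begin{lemma}\label{lem langlands}
Let $\Phi\in\cD$ and suppose that
\begin{equation}\label{eq no residue}
\int_0^\infty\Phi(\bfa(t)g)\,t^{-(n+1)/2}\,d^\times t=0,\qquad g\in G.
\end{equation}
Then $\norm{E_\Phi}_r\ll\norm\Phi_r$ for every $r\ge0$.
\end{lemma}

\begin{proof}
We have $\fx E_\Phi=E_{\fx\Phi}$, and $\fx\Phi$ also satisfies \eqref{eq no residue}. So it suffices to take $r=0$. Expand $\Phi$ according to $K$-types and cuspidal representations of $\GL_n\times\GL_n$. The expansion converges in all Sobolev norms, and it preserves \eqref{eq no residue} and any compact set containing $y(\operatorname{supp}\Phi)$. By Lemma \ref{lem decay} we may assume that the expansion is finite.

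Put $\Phi_z(g)=\int_0^\infty\Phi(\bfa(t)g)t^{-n/2-z}\,d^\times t$. It lies in a finite sum of representations induced from $\pi'\abs{\det}^z\otimes\pi\abs{\det}^{-z}$, where $\pi$ and $\pi'$ are cuspidal with trivial central characters. Langlands' inner product formula \cite[II.2]{MW95} states that for large $z_0$
\[
\norm{E_\Phi}_0^2=c\int_{\Re z=z_0}\big(\langle\Phi_z,\Phi_{-\bar z}\rangle+\langle M(z)\Phi_z,\Phi_{\bar z}\rangle\big)\,\abs{dz},
\]
where $M(z)$ is the standard intertwining operator and $c>0$ depends only on the measures. The contour can be moved to $\Re z=0$, on which $M(z)$ is unitary, across finitely many simple poles on the positive real axis \cite[IV.3]{MW95}. By the description of the residual spectrum of $\GL_{2n}$ in \cite{MW89}, the only possible pole is $z=\frac12$. It contributes nothing, because \eqref{eq no residue} says that $\Phi_{1/2}=0$. Hence
\[
\norm{E_\Phi}_0^2\le2c\int_\R\norm{\Phi_{i\tau}}^2\,d\tau\ll\norm\Phi_0^2
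\]
by the Plancherel formula.
\end{proof}

\subsection{Rankin--Selberg $L$-functions}\label{ss RS}

We use the following facts from \cite{JS}, \cite[Appendice]{MW89} and \cite{GS}. The Euler product $L(s,\pi\times\tilde\pi)$ converges absolutely for $\Re s>1$, and its reciprocal is bounded on every half plane $\Re s\ge\sigma>1$. It continues to $\Re s>0$, where its only singularity is a simple pole at $s=1$, and it has polynomial growth in vertical strips.

\section{Parabolic orbits and genera}\label{sec orbits}

The orbit $\cX=\Gamma\cdot Q_0$ is the set of all even unimodular matrices of signature $(n,n)$ \cite[Chapter V, \S2]{Ser}. The map $\gamma\mapsto Q=\gamma\cdot Q_0$ identifies $\Gamma_P\bs\Gamma/\Gamma_H$ with $\Gamma_P\bs\cX$. We write
\[
Q=\begin{pmatrix}A&B\\\tp B&S\end{pmatrix},\qquad\Gamma_\gamma=\Gamma_H\cap\gamma^{-1}P\gamma .
\]
If $\Psi$ is a function on $\cY_P$ such that $E_{\abs\Psi}$ is bounded, then
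\begin{equation}\label{eq unfold}
\int_{\Gamma_H\bs H}E_\Psi(h)\,dh=\sum_{\gamma\in\Gamma_P\bs\Gamma/\Gamma_H}\ \int_{\Gamma_\gamma\bs H}\Psi(\gamma h)\,dh
\end{equation}
with absolute convergence. We sort the terms by the rank and the signature of the block $S$.

\subsection{The open orbits}

Let $\cX^\circ$ be the set of $Q\in\cX$ for which $S$ has signature $(p,q)$. For such $Q$ define $S'$ by $S'^{-1}=BS^{-1}\tp B-A$, so that
\begin{equation}\label{eq schur}
Q=\bfu(BS^{-1})\cdot\diag(-S'^{-1},S).
\end{equation}
The pair $(S',S)$ is invariant under $U$, and $\bfm(a,b)$ sends it to $(a\cdot S',b\cdot S)$. The next lemma is the gluing construction of \cite[\S1.6]{Nik} in matrix form.

\begin{lemma}\label{lem glue}
The $\Gamma_U$-orbits in $\cX^\circ$ are in $\Gamma_M$-equivariant bijection with the triples $(S',S,\iota)$, where $S'$ and $S$ are forms and $\iota:\Delta_{S'}\to\Delta_S$ is an isometry. For given $S'$ and $S$ the number of isometries is $e_\cG$ if both lie in one genus $\cG$, and it is zero otherwise.
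\end{lemma}

\begin{proof}
Let $Q\in\cX^\circ$. By \eqref{eq schur}, the matrix $S'$ has signature $(p,q)$, we have $\abs{\det S'}=\abs{\det S}$, and the first block row of $Q^{-1}$ is $(-S',\,S'BS^{-1})$. Since $Q^{-1}=Q^{-1}\cdot Q$ is even, $S'$ is a form and $S'BS^{-1}$ is integral. Therefore $x\mapsto xB$ induces a homomorphism $\iota:\Delta_{S'}\to\Delta_S$. It preserves the quadratic forms because $BS^{-1}\tp B-S'^{-1}=A$ is even. The bilinear form on $\Delta_{S'}$ is non-degenerate and the two groups have the same order, so $\iota$ is bijective.

Conversely, an isometry $\iota$ is induced by an integral matrix $B$, which is unique up to $B\mapsto B+YS$ with $Y$ integral. This ambiguity is exactly the action of $\Gamma_U$. The matrix $A=BS^{-1}\tp B-S'^{-1}$ satisfies $xA\tp x\in2\Z$ for all $x\in\Z^n$, so it is even. By \eqref{eq schur} the resulting $Q$ is unimodular of signature $(n,n)$.

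The last assertion holds because two even matrices of the same signature lie in the same genus if and only if their discriminant forms are isometric \cite[Corollary 1.9.4]{Nik}.
\end{proof}

\subsection{The orbits that meet the cusp}

\begin{lemma}\label{lem cusp orbits}
Let $\Psi$ be a cuspidal function on $\cY_P$ that vanishes where $y\le1$, and suppose that $E_{\abs\Psi}$ is bounded. Then
\[
\int_{\Gamma_H\bs H}E_\Psi(h)\,dh=\frac12\int_0^\infty t^{-(n-1)/2}\int_{K_H}\int_{\cY_n}\Psi(\bfa(t)\bfd(a)k)\,d^1a\,dk\,d^\times t .
\]
\end{lemma}

\begin{proof}
We examine the terms of \eqref{eq unfold}.

Suppose first that $\det S\ne0$. For $g\in\gamma H$ we have $S=g_{\mathrm{low}}Q_0\tp g_{\mathrm{low}}$. Since $Q_0$ is an orthogonal matrix, the Cauchy--Binet formula and the Cauchy--Schwarz inequality give $1\le\abs{\det S}\le y(g)^{-1}$. So $\Psi$ vanishes on $\gamma H$.

Suppose next that $0<\rank S<n$. Equip $\Q^{2n}$ with the bilinear form $Q_0$, let $\sL$ be the span of the last $n$ rows of $\gamma$, and put $\sL_0=\sL\cap\sL^\perp$. Then $0\ne\sL_0\ne\sL$, and $\gamma^{-1}P\gamma$ is the stabilizer of $\sL$. Let $N$ be the unipotent radical of the stabilizer of $\sL_0$ in $H$. It acts trivially on $\sL_0$ and on $\sL_0^\perp/\sL_0$, and restriction to $\sL_0^\perp$ maps it onto
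\[
\Hom(\sL_0^\perp/\sL_0,\sL_0)_\R=\Hom(\sL^\perp/\sL_0,\sL_0)_\R\oplus\Hom(\sL/\sL_0,\sL_0)_\R .
\]
Hence $\gamma N\gamma^{-1}\subset P$. Since $\sL^\perp$ is dual to $\Q^{2n}/\sL$, the image of $\gamma N\gamma^{-1}$ in $M$ is the unipotent radical of a proper rational parabolic subgroup. Cuspidality gives
\[
\int_{\Gamma_N\bs N}\Psi(\gamma vh)\,dv=0,\qquad h\in H.
\]
The group $\Gamma_\gamma$ normalizes $N$ and contains the cocompact lattice $\Gamma_N$. Integrating in stages through the closed subgroup $\Gamma_\gamma N$ shows that the term of $\gamma$ is zero.

Finally suppose that $S=0$. Then $B\in\GL_n(\Z)$, and after applying an element of $\Gamma_M$ we have $B=1$. Write $A=Y+\tp Y$ with $Y$ integral, so that $Q=\bfu(Y)\cdot Q_0$. Thus there is a single such double coset, represented by $\gamma=1$. Its term is the stated integral, by \eqref{eq haar}. Indeed, in the coordinates $h=\bfu(B)\bfd(a)k$ we have $dh=\abs{\det a}^{1-n}dB\,d^\times a\,dk$, and $t=\abs{\det a}^2$.
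\end{proof}

\section{Local theory: the classical variance}

\subsection{Matrix coefficients on the orthogonal group}

\begin{lemma}\label{lem coeff}
For every $\pi$ there is $\theta\in[0,\frac12)$ such that
\[
\int_{\Ort_J}\abs{\langle R(o)\phi,\phi'\rangle}\,\det(1+o\,\tp o)^{1-\sigma}\,do<\infty
\]
for all $\phi,\phi'\in\cC_\pi$ and all $\sigma>\frac12+\theta$. In particular $\cV(\phi,\phi')$ converges absolutely.
\end{lemma}

\begin{proof}
The space $\cC_\pi$ realizes the smooth vectors of $\pi_\infty$, which is unitary and generic. By \cite{Vog}, $\pi_\infty$ is parabolically induced from a tempered representation twisted by a real exponent $\nu=(\nu_1,\dots,\nu_n)$ with $\theta:=\max\abs{\nu_i}<\frac12$. Write a matrix coefficient of $\pi_\infty$ as an integral over $\Ort(n)$ of matrix coefficients of the inducing representation. Smooth matrix coefficients of a tempered representation are bounded by the Harish-Chandra function times continuous seminorms of the two vectors \cite{CHH,Sun}. It follows that $\abs{\langle R(g)\phi,\phi'\rangle}$ is bounded by a multiple of the spherical function of real parameter $\nu$.

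An element $o\in\Ort_J$ has singular values $e^{\pm t_i}$ for $1\le i\le\min(p,q)$, where $t_1\ge t_2\ge\dots\ge0$, and its other singular values equal one. The estimates for spherical functions in \cite[Proposition 7.15]{Kna} give
\[
\abs{\langle R(o)\phi,\phi'\rangle}\ll_{\phi,\phi'}(1+t_1)^{O(1)}\exp\Big(\sum_i\big(2\theta-(n+1-2i)\big)t_i\Big).
\]
In Cartan coordinates the Haar measure of $\Ort_J$ has density $O(\exp\sum_i(n-2i)t_i)$, and $\det(1+o\,\tp o)\asymp\exp\sum_i2t_i$. Apart from a polynomial factor, the integrand is therefore $O(\exp\sum_i(1+2\theta-2\sigma)t_i)$.
\end{proof}

\subsection{Sections supported on an open orbit}

Put $\eta=\bfu(-J)\,w\,\bfu(\frac12J)$. Then $\eta\cdot Q_0=\diag(-J,J)$. The double coset $P\eta H$ is the open set of $g\in G$ for which the lower right block of $g\cdot Q_0$ has signature $(p,q)$. The stabilizer of $\diag(-J,J)$ in $P$ is
\[
M_\eta=\{\bfm(o',o):o',o\in\Ort_J\},
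\]
and we give it the measure $dl=do'\,do$. For $l=\bfm(o',o)$ write $\jmath(l)=\jmath(o',o)=\eta^{-1}l\eta\in H$. It follows from \eqref{eq commute} that
\begin{equation}\label{eq diagonal}
\jmath(o,o)=\bfd(o),\qquad o\in\Ort_J .
\end{equation}

Fix $f\in C_c^\infty(H)$ with $f\ge0$ and $\int_Hf=1$. Let $\phi,\phi'\in\cC$. For a function $W$ on $\R_{>0}$ define a left $\Gamma_PU$-invariant function on $P$ by
\[
\psi_W(\xi)=y(\xi)^{(n-1)/2}\,W(y(\xi)^{-1})\,\overline{\phi'(a)}\,\phi(b),\qquad\xi\in U\bfm(a,b).
\]
Define $\Phi_W$ on $\cY_P$ to be zero outside $P\eta H$, and by
\begin{equation}\label{eq section}
\Phi_W(\xi\eta h)=\int_{M_\eta}\psi_W(\xi l)\,f(\jmath(l)^{-1}h)\,dl,\qquad\xi\in P,\ h\in H .
\end{equation}
The right hand side is invariant under $(\xi,h)\mapsto(\xi l_0,\jmath(l_0)^{-1}h)$ for $l_0\in M_\eta$, so $\Phi_W$ is well defined. It vanishes on $H$, and
\begin{equation}\label{eq scaling}
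\Phi_W(\bfa(t)g)=t^{(n+1)/2}\,\Phi_{W_t}(g).
\end{equation}

\begin{lemma}\label{lem section}
Let $W\in C_c^\infty(\R_{>0})$. Then $\Phi_W\in\cD$, the set $y(\operatorname{supp}\Phi_W)$ lies in a compact set determined by $\operatorname{supp}W$, and for every $r$
\[
\norm{\Phi_W}_r\ll_r\norm W_r\norm\phi_r\norm{\phi'}_r .
\]
If $\widetilde W(1)=0$ then $\Phi_W$ satisfies \eqref{eq no residue}.
\end{lemma}

\begin{proof}
The support of $\Phi_W$ lies in the closed subset $P\eta\operatorname{supp}f$ of $G$. The map $(\xi,h)\mapsto\xi\eta h$ is a submersion. So the compact set $K\cap P\eta\operatorname{supp}f$ can be covered by finitely many relatively compact open subsets of $G$, on a neighborhood of the closure of each of which there is a smooth section $g\mapsto(\xi(g),h(g))$. For $g$ in such a subset and $\xi\in P$,
\[
\Phi_W(\xi g)=\int_{M_\eta}\psi_W(\xi\,\xi(g)\,l)\,f(\jmath(l)^{-1}h(g))\,dl,
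\]
and $l$ may be restricted to a fixed compact set. This shows that $\Phi_W$ is smooth and cuspidal, and it gives the assertion on the support.

Differentiate this formula in $g$. For $k\in K$, the function $\xi\mapsto\fx\Phi_W(\xi k)$ becomes an integral, over a fixed compact set and with bounded coefficients, of right translates of derivatives of $\psi_W$ of order at most $\deg\fx$. In Iwasawa coordinates the measure on $\cY_P$ is a constant multiple of $t^{-n}d^\times t\,d^1a\,d^1b\,dk$, and
\[
\int_0^\infty\abs{t^{(n-1)/2}W(t^{-1})}^2\,t^{-n}\,d^\times t=\int_0^\infty\abs{W(x)}^2\,dx .
\]
The bound for $\norm{\Phi_W}_r$ follows. The last assertion follows from \eqref{eq scaling}, because $\int_0^\infty W_t(x)\,d^\times t=x^{-1}\widetilde W(1)$.
\end{proof}

\subsection{The closed orbit integral of an intertwined section}

Write $\Phi^s$ for $\Phi_W$ when $W(x)=x^{-s}$. Since cusp forms are bounded, $\abs{\Phi^s}$ is bounded by a multiple of $y^{(n-1)/2+\Re s}$. Hence for large $\Re s$ the integral
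\[
Z(s)=\int_{K_H}\int_{\cY_n}\int_{\Mat_n(\R)}\Phi^s(w\bfu(Y)\bfd(a)k)\,dY\,d^1a\,dk
\]
converges absolutely.

\begin{proposition}\label{prop local}
For large $\Re s$ we have
\begin{equation}\label{eq local}
Z(s)=\int_H\int_{\Ort_J}f(h)\,\langle R(o)\phi,\phi'\rangle\,y(\jmath(1,o)h)^{s-1}\,do\,dh .
\end{equation}
Let $\phi\in\cC_\pi$ and $\phi'\in\cC_{\pi'}$. If $\pi\ne\pi'$ then $Z(s)=0$. If $\pi=\pi'$ then $Z(s)$ extends holomorphically to $\Re s>\frac12+\theta$, it is bounded on closed vertical strips in this region, and
\[
Z(1)=\cV(\phi,\phi').
\]
\end{proposition}

\begin{proof}
By \eqref{eq commute} and the substitution $Y\mapsto aY\tp a$, we may replace the integrand of $Z(s)$ by $\Phi^s(\bfm(a,a)w\bfu(Y)k)$. The lower right block of $w\bfu(Y)k\cdot Q_0$ is $S=Y+\tp Y$. So we may restrict to $Y=\frac12\,b\cdot J+B$ with $b\in\GL_n(\R)/\Ort_J$ and $B$ alternating. By \eqref{eq lebesgue} and \eqref{eq gauge} we have $dY=\abs{\det b}^{n+1}\,d\dot b\,dB$, where $d\dot b$ is the quotient of $d^\times b$ by $do$. Moreover,
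\[
w\bfu(Y)=\bfm(b,b)\,\bfu(J)\,\eta\,\bfd(b)^{-1}\bfu(B).
\]

For $h\in H$, formula \eqref{eq section} gives
\begin{multline*}
\int_{\cY_n}\Phi^s(\bfm(ab,ab)\eta h)\,d^1a\\
=\abs{\det b}^{1-n-2s}\int_{\Ort_J}\int_{\Ort_J}\langle R(o)\phi,R(o')\phi'\rangle\,f(\jmath(o',o)^{-1}h)\,do'\,do .
\end{multline*}
Replace $o$ by $o'o$. By \eqref{eq diagonal} the integrand on the right becomes
\[
\langle R(o)\phi,\phi'\rangle\,f(\jmath(1,o)^{-1}\bfd(o')^{-1}h).
\]
Take $h=\bfd(b)^{-1}\bfu(B)k$ and combine the integrals over $b$ and $o'$ into one integral over $\GL_n(\R)$. We obtain
\begin{multline*}
Z(s)=\int_{\Ort_J}\langle R(o)\phi,\phi'\rangle\int_{K_H}\int_{\Alt_n(\R)}\int_{\GL_n(\R)}\abs{\det b}^{2-2s}\\
\times f\big(\jmath(1,o)^{-1}\bfd(b)^{-1}\bfu(B)k\big)\,d^\times b\,dB\,dk\,do .
\end{multline*}
Here $\abs{\det b}^{-2}=y(\bfd(b)^{-1}\bfu(B)k)$. By \eqref{eq haar} the inner triple integral equals
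\[
\int_Hy(h)^{s-1}f(\jmath(1,o)^{-1}h)\,dh ,
\]
and \eqref{eq local} follows. The same computation with $\phi=\phi'=1$ and $s$ real has non-negative integrands, which justifies the changes of order.

The last $n$ rows of $\eta^{-1}\bfm(1,o)$ form the matrix $(1,\,Jo)$. Therefore
\[
y(\jmath(1,o)h)\asymp\det(1+o\,\tp o)^{-1},\qquad h\in\operatorname{supp}f .
\]
The remaining assertions follow from \eqref{eq local}, the orthogonality of $\cC_\pi$ and $\cC_{\pi'}$ for $\pi\ne\pi'$, and Lemma \ref{lem coeff}.
\end{proof}

\section{Global theory: a Maass--Selberg relation for orthogonal periods}

We keep $\phi,\phi'\in\cC$ fixed. For $W\in C_c^\infty(\R_{>0})$ write $E_W=E_{\Phi_W}$ and
\[
\cS(W)=\sum_\cG\tilde\mu_\cG(\phi)\,\overline{\tilde\mu_\cG(\phi')}\,W(D_\cG).
\]
This is a finite sum. Lemmas \ref{lem langlands} and \ref{lem section} give
\begin{equation}\label{eq EW}
\norm{E_W}_r\ll_r\norm W_r\norm\phi_r\norm{\phi'}_r\qquad\text{if }\widetilde W(1)=0 .
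\end{equation}

\subsection{The open term}

\begin{proposition}\label{prop open}
We have $\int_{\Gamma_H\bs H}E_W(h)\,dh=\cS(W)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem decay} we may apply \eqref{eq unfold}. Only the double cosets with $Q=\gamma\cdot Q_0\in\cX^\circ$ contribute. Let $(S',S,\iota)$ be the triple attached to $Q$ by Lemma \ref{lem glue}, and put
\[
\xi=\bfu(BS^{-1})\,\bfm(g_{S'},g_S).
\]
By \eqref{eq schur} we have $Q=\xi\eta\cdot Q_0$, so $\gamma\in\xi\eta H$. Let $\Gamma^Q$ be the stabilizer of $Q$ in $\Gamma_P$, and let $\Theta=\xi^{-1}\Gamma^Q\xi\subset M_\eta$. The term of $\gamma$ equals
\begin{equation}\label{eq one term}
\int_{\jmath(\Theta)\bs H}\int_{M_\eta}\psi_W(\xi l)\,f(\jmath(l)^{-1}h)\,dl\,dh=\int_{\Theta\bs M_\eta}\psi_W(\xi l)\,dl ,
\end{equation}
since both sides are the integral of $\psi_W(\xi l)f(\jmath(l)^{-1}h)$ over $\Theta\bs(M_\eta\times H)$.

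The group $\Gamma_U$ acts freely on $\cX^\circ$. So projection to $M$ identifies $\Gamma^Q$ with the stabilizer of $\iota$ in $\Aut(S')\times\Aut(S)$. The index of this stabilizer is the size $\nu(\iota)$ of the orbit of $\iota$. Since $y(\xi)=D^{-1}$ with $D=\abs{\det S}$, the integral \eqref{eq one term} equals
\[
\nu(\iota)\,D^{-(n-1)/2}\,W(D)\,\mu_S(\phi)\,\overline{\mu_{S'}(\phi')} .
\]
The sum over double cosets is a sum over the classes of $S'$ and $S$ and over the orbits of $\iota$. By Lemma \ref{lem glue}, the sum of $\nu(\iota)$ over these orbits is $e_\cG$ if $S'$ and $S$ lie in one genus $\cG$, and zero otherwise.
\end{proof}

\subsection{The closed term}

Define
\[
\cZ(W)=\int_{K_H}\int_{\cY_n}(E_W)_P(\bfd(a)k)\,d^1a\,dk .
\]
By Lemmas \ref{lem decay} and \ref{lem section}, $\cZ$ is a distribution on $\R_{>0}$.

\begin{lemma}\label{lem closed}
Let $W\in C_c^\infty(\R_{>0})$.
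\begin{enumerate}
\item\label{part Z bound} There is $r=r(n)$ such that $\abs{\cZ(W)}\ll\norm{E_W}_r$.
\item\label{part Z scale} For $t>0$ we have
\[
t^{-(n-1)/2}\int_{K_H}\int_{\cY_n}(E_W)_P(\bfa(t)\bfd(a)k)\,d^1a\,dk=\cZ(W_{1/t}).
\]
In particular $\cZ(W_X)\to0$ as $X\to0$.
\item\label{part Z limit} Let $\phi\in\cC_\pi$ and $\phi'\in\cC_{\pi'}$. If $\pi\ne\pi'$ then $\cZ=0$. If $\pi=\pi'$ then
\[
\lim_{X\to\infty}\cZ(W_X)=\widetilde W(1)\,\frac{L(1,\pi,\Ad)}{2\,L(2,\pi\times\tilde\pi)}\,\cV(\phi,\phi').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $y(g)=1$ then $\lambda(ug)\ge\lambda_M(g)$ for all $u\in U$, by Lemma \ref{lem minkowski}\eqref{part lower}. So \eqref{eq sobolev} bounds each derivative of $(E_W)_P$ on the set $y=1$ by $\lambda_M^{-N_0}$ times a Sobolev norm of $E_W$. Since $(E_W)_P$ is cuspidal, Lemma \ref{lem arthur}\eqref{part arthur M} gives \eqref{part Z bound}.

As $\Phi_W$ vanishes on $H$, we have $(E_W)_P=\cM\Phi_W$ on $H$ by \eqref{eq constant}. Conjugation by $\bfa(t)$ multiplies the measure on $U(\A)$ by $t^n$, and $w\bfa(t)=\bfa(t)^{-1}w$. Together with \eqref{eq scaling} this gives
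\[
\cM\Phi_W(\bfa(t)g)=t^{\,n-(n+1)/2}\,\cM\Phi_{W_{1/t}}(g),
\]
which is the identity in \eqref{part Z scale}. Its left hand side tends to zero as $t\to\infty$, because $E_W$ is bounded.

For \eqref{part Z limit}, Mellin inversion gives $\Phi_W=\frac1{2\pi i}\int_{\Re s=\sigma}\widetilde W(s)\Phi^s\,ds$. The function $a\mapsto\overline{\phi'(\tp a^{-1})}$ has the Satake parameters of $\pi'$. So at every prime, $\Phi^s$ is a spherical vector in the representation induced from $\pi'\abs{\det}^{s-1/2}\otimes\pi\abs{\det}^{1/2-s}$. For large $\sigma$ the integral $\cM\Phi^s$ converges absolutely, uniformly on $\Re s=\sigma$. The Gindikin--Karpelevich formula \cite{Lan} evaluates its finite part, and we find
\[
\cZ(W_X)=\frac1{2\pi i}\int_{\Re s=\sigma}\widetilde W(s)\,X^{s-1}\,\frac{L(2s-1,\pi'\times\tilde\pi)}{L(2s,\pi'\times\tilde\pi)}\,Z(s)\,ds .
\]
If $\pi\ne\pi'$ then $Z(s)=0$ by Proposition \ref{prop local}. If $\pi=\pi'$ then Proposition \ref{prop local} and Section \ref{ss RS} allow us to move the contour to a line $\Re s=\sigma_1$ with $\frac12+\theta<\sigma_1<1$. The integral over that line tends to zero as $X\to\infty$. The only possible pole in between is $s=1$, and the residue there is the stated limit.
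\end{proof}

\subsection{Comparison of the two terms}

\begin{theorem}[Maass--Selberg relation]\label{thm MS}
For $W\in C_c^\infty(\R_{>0})$ we have
\[
\cS(\partial W)=\int_{\Gamma_H\bs H}\Lambda^TE_{\partial W}(h)\,dh+\frac12\,\cZ(W_{1/T}).
\]
Consequently, for some $r=r(n)$,
\begin{equation}\label{eq MS}
\cS(\partial W)=\frac12\,\cZ(W_{1/T})+O\big(\norm W_r\norm\phi_r\norm{\phi'}_r\big).
\end{equation}
\end{theorem}

\begin{proof}
Put $\Psi=(E_{\partial W})_P\cdot\mathbf 1_{y>T}$. By Lemma \ref{lem decay} and Lemma \ref{lem minkowski}\eqref{part upper}, $\abs\Psi$ is bounded by a multiple of every power of $\lambda$. So $E_{\abs\Psi}$ is bounded, by Lemma \ref{lem minkowski}\eqref{part count}. Now integrate \eqref{eq truncation} over $\Gamma_H\bs H$. The left hand side gives $\cS(\partial W)$ by Proposition \ref{prop open}. By Lemma \ref{lem cusp orbits}, Lemma \ref{lem closed}\eqref{part Z scale} and \eqref{eq dilation},
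\begin{align*}
\int_{\Gamma_H\bs H}E_\Psi(h)\,dh&=\frac12\int_T^\infty\cZ\big((\partial W)_{1/t}\big)\,d^\times t\\
&=\frac12\int_0^{1/T}\frac d{dX}\cZ(W_X)\,dX=\frac12\,\cZ(W_{1/T}).
\end{align*}
This proves the identity.

By \eqref{eq sobolev} and Lemma \ref{lem arthur}\eqref{part arthur G} we have $\sup\abs{\Lambda^TE_{\partial W}}\ll\norm{E_{\partial W}}_r$. Since $\widetilde{\partial W}(1)=0$, the estimate \eqref{eq MS} follows from \eqref{eq EW}.
\end{proof}

\begin{corollary}\label{cor key}
There is $r=r(n)$ such that
\[
\abs{\cS(W)}\ll\norm W_r\norm\phi_r\norm{\phi'}_r
\]
for all $W\in C_c^\infty(\R_{>0})$ with $\widetilde W(1)=\widetilde W'(1)=0$.
\end{corollary}

\begin{proof}
Apply \eqref{eq MS} to the function $W^\flat$ of \eqref{eq primitive}. The Mellin transform of $(W^\flat)_{1/T}$ vanishes at $1$, so the closed term is bounded by Lemma \ref{lem closed}\eqref{part Z bound} and \eqref{eq EW}.
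\end{proof}

\section{The arithmetic variance and its consequences}

We now prove the statements of Section \ref{sec intro}. Fix a real valued function $\omega\in C_c^\infty((0,1))$ with $\widetilde\omega(1)=1$ and $\widetilde\omega'(1)=0$.

\begin{proof}[Proof of Theorem \ref{thm exist}]
Let $r$ be large enough for \eqref{eq MS} and Corollary \ref{cor key}. By homogeneity we may assume that $\norm\phi_r\le1$ and $\norm{\phi'}_r\le1$.

Put $F(X)=\cS(\omega_X)$. Since $D_\cG\ge1$, this function vanishes for $X\le1$. By \eqref{eq dilation} and Corollary \ref{cor key},
\[
\Big(X\frac d{dX}\Big)^2F(X)=\cS\big((\partial^2\omega)_X\big)\ll X^{-1/2}.
\]
Integrating twice from $X=1$, we find bounded constants $\cB=\cB(\phi,\phi')$ and $\cB'=\cB'(\phi,\phi')$ such that for $X\ge1$
\begin{equation}\label{eq limits}
\cS\big((\partial\omega)_X\big)=\cB+O(X^{-1/2}),\qquad\cS(\omega_X)=\cB\log X+\cB'+O(X^{-1/2}).
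\end{equation}
As $\omega$ is real, $\cB$ and $\cB'$ are limits of hermitian forms. They are continuous because they are bounded on the unit ball of $\norm\cdot_r$.

Let $W\in C_c^\infty((0,2))$ and put $\alpha=\widetilde W(1)$ and $\beta=\widetilde W'(1)$. Both are $O(\norm W_0)$. The Mellin transform of $W-\alpha\omega-\beta\partial\omega$ vanishes to second order at $1$. So Corollary \ref{cor key}, \eqref{eq dilation} and \eqref{eq limits} give
\[
\cS(W_X)=\alpha(\cB\log X+\cB')+\beta\cB+O(\norm W_rX^{-1/2}).
\]
Multiplying by $X$ gives part \eqref{part smooth}.

By polarization it suffices to prove part \eqref{part sharp} when $\phi=\phi'$, and then the summands are non-negative. Put $\rho=\frac14X^{-1/(2r+2)}$. Choose smooth functions $W^\pm$ with values in $[0,1]$ and $\norm{W^\pm}_r\ll\rho^{-r}$ as follows: $W^-$ is supported in $[\frac1{2X},1]$ and equals one on $[\frac1X,1-\rho]$, while $W^+$ is supported in $[\frac1{2X},1+\rho]$ and equals one on $[\frac1X,1]$. The sum in part \eqref{part sharp} lies between the two smoothed sums. By part \eqref{part smooth} it differs from the stated main term by
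\[
O(\rho X\log X+\rho^{-r}X^{1/2})=O(X^{1-1/(2r+3)}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm factor}]
Apply \eqref{eq MS} with $W=\omega_X$. The error term tends to zero by \eqref{eq dilation}, so \eqref{eq limits} gives
\[
\cB(\phi,\phi')=\frac12\lim_{X\to\infty}\cZ(\omega_{X/T}).
\]
Both assertions now follow from Lemma \ref{lem closed}\eqref{part Z limit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor maass}]
Let $v$ be the volume of $\Ort(n)$. Integrating a Gaussian on $\Mat_n(\R)$ by means of \eqref{eq gauge} gives $v=\prod_{j=1}^n2\pi^{j/2}/\Gamma(j/2)$. By Minkowski's formula, $\cY_n$ has volume $\zeta(2)\cdots\zeta(n)$. Hence
\[
\mu_S(\phi)=\frac{v\,\phi(S)}{\#\Aut(S)},\qquad\cV(\phi,\phi)=v\,\zeta(2)\cdots\zeta(n).
\]
Insert these values in Theorems \ref{thm exist} and \ref{thm factor} and divide by $v^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor sqrt}]
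By Lemma \ref{lem volume} we have
\begin{equation}\label{eq compare}
\abs{\tilde\mu_\cG(\phi)}^2=D_\cG^{o(1)}\,\frac{\abs{\mu_\cG(\phi)}^2}{\vol(\cG)} .
\end{equation}
So Theorem \ref{thm exist} gives $\sum_{D_\cG\le X}\abs{\mu_\cG(\phi)}^2/\vol(\cG)\ll_{\phi,\varepsilon}X^{1+\varepsilon}$. Part \eqref{part almost} follows from Chebyshev's inequality on dyadic ranges. Part \eqref{part linnik} follows from Theorem \ref{thm exist}, the Cauchy--Schwarz inequality and Lemma \ref{lem number}, since $e_\cG\ge1$.

For part \eqref{part omega}, suppose that $\mu_\cG(\phi)\ll\vol(\cG)^{1/2-\kappa}$ with $\kappa>0$. As $\phi$ is bounded, we then have
\[
\frac{\abs{\mu_\cG(\phi)}^2}{\vol(\cG)}\ll_\phi\min\big(\vol(\cG),\vol(\cG)^{-2\kappa}\big)\le1 .
\]
Let $D_2$ be the squarefull part of $D=D_\cG$. The group $\Delta_S$ is generated by $n$ elements, and its $\ell$-part has at most two isometries if $\ell$ divides $D$ exactly once. So $e_\cG\le D^{o(1)}D_2^n$. There are $O(X^{1-1/8n})$ integers $D\le X$ with $D\le X^{1/2}$ or $D_2>X^{1/4n}$. For all other $D\le X$, Lemma \ref{lem volume} gives $\vol(\cG)\ge X^{1/4-o(1)}$. By \eqref{eq compare} and Lemma \ref{lem number},
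\[
\sum_{D_\cG\le X}\abs{\tilde\mu_\cG(\phi)}^2\le X^{1-1/8n+o(1)}+X^{1-\kappa/2+o(1)},
\]
and therefore $\cB(\phi,\phi)=0$.

Finally, let $q=0$ and let $\phi\ne0$ be $\Ort(n)$-invariant. Its components $\phi_\pi\in\cC_\pi$ are also invariant, so $\cV(\phi_\pi,\phi_\pi)=v\norm{\phi_\pi}_0^2$. Theorem \ref{thm factor} gives $\cB(\phi,\phi)=\sum_\pi\cB(\phi_\pi,\phi_\pi)>0$.
\end{proof}

\appendix
\section{The volume of a genus and the number of genera}\label{app volume}

The two estimates below enter only in the proof of Corollary \ref{cor sqrt}. They are consequences of the classical theory, and we include the arguments in order to make the role of $e_\cG$ explicit.

\begin{lemma}\label{lem volume}
For $n\ge3$ we have $\vol(\cG)=e_\cG^{-1}D_\cG^{(n-1)/2+o(1)}$ as $D_\cG\to\infty$.
\end{lemma}

\begin{proof}
Let $S\in\cG$ and $D=D_\cG$. Siegel's mass formula \cite{Sie} states that
\[
\vol(\cG)=c\,D^{(n+1)/2}\prod_\ell\alpha_\ell^{-1}.
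\]
Here $c>0$ depends only on $(p,q)$, and $2\alpha_\ell$ is the volume of $\Ort(S,\Z_\ell)$ for the fibre measure of the map $g\mapsto g\cdot S$. The fibre measure is formed from the Haar measures that give volume one to the integral matrices and to the integral symmetric matrices.

The group $\Ort(S,\Z_\ell)$ maps onto $\Ort(\Delta_S\otimes\Z_\ell)$ \cite[Theorem 1.9.5]{Nik}. The kernel consists of its elements of the form $g=1+SY$ with $Y\in\Mat_n(\Z_\ell)$. For any such matrix,
\[
g\cdot S-S=S\,F(Y)\,S,\qquad F(Y)=Y+\tp Y+YS\tp Y .
\]
The map $Y\mapsto SY$ has modulus $\abs D_\ell^n$, and the map $F\mapsto SFS$ on symmetric matrices has modulus $\abs D_\ell^{n+1}$. So if $\beta_\ell$ is the fibre volume of $F^{-1}(0)$ in $\Mat_n(\Z_\ell)$, then
\[
2\alpha_\ell=\#\Ort(\Delta_S\otimes\Z_\ell)\,\abs D_\ell^{-1}\beta_\ell,
\qquad
\vol(\cG)=c\,\frac{D^{(n-1)/2}}{e_\cG}\prod_\ell\frac2{\beta_\ell}.
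\]

The polynomials $F_{ij}$ for $i<j$ and $\frac12F_{ii}$ have integral coefficients. Let $N_\ell\ge1$ be the number of their common zeros modulo $\ell$. At such a zero the matrix $C=1+YS$ is invertible over $\Z_\ell$, because $C(1+\tp YS)=1+F(Y)S$. So the differential $Y'\mapsto Y'\,\tp C+C\,\tp Y'$ of $F$ maps $\Mat_n(\Z_\ell)$ onto the even matrices. Hensel's lemma gives
\[
\beta_\ell=\abs2_\ell^{-n}\,\ell^{-n(n-1)/2}N_\ell .
\]
In particular $\beta_2\asymp1$.

For odd $\ell$ we may assume that $S\equiv\diag(S_0,0)$ modulo $\ell$, with $S_0$ non-degenerate of size $m$. Solve $F(Y)\equiv0$ block by block. The upper left block $Y_0$ is determined by the element $1+S_0Y_0$ of $\Ort(S_0,\F_\ell)$, and the lower left block is arbitrary. These two determine the upper right block and the symmetric part of the lower right block. Hence
\[
\beta_\ell=\ell^{-m(m-1)/2}\,\#\Ort(S_0,\F_\ell).
\]
This is always $\asymp1$, and it equals $2+O(\ell^{-2})$ when $m=n\ge3$, that is, when $\ell\nmid D$. It follows that $\prod_\ell2/\beta_\ell=D^{o(1)}$.
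\end{proof}

\begin{lemma}\label{lem number}
The number of genera with $D_\cG=D$ is $O_\varepsilon(D^\varepsilon)$ for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
We use the Jordan decomposition over $\Z_\ell$ \cite[Chapter 15, \S7]{CS}. For $\ell\nmid2D$ the determinant fixes the $\Z_\ell$-class. For $\ell\mid2D$, let $j$ be the exponent of $\ell$ in $D$. There are at most $(j+1)^n$ choices for the scales and ranks of the constituents, and $O(1)$ classes for each choice. The product of these bounds over $\ell\mid2D$ is $O_\varepsilon(D^\varepsilon)$.
\end{proof}

\end{document}
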